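\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{exs}{\begin{trivlist}\item[]{\bf Examples:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}

\newcommand{\lie}[1]{\mathfrak{#1}}
\def\ad{\mathop{\rm ad}\nolimits}
\def\Ad{\mathop{\rm Ad}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}
\def\Hess{\mathop{\rm Hess}\nolimits}
\newcommand{\C}{\mathbf{C}}

\begin{document}
\title{Scaling the Higgs field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A stable Higgs bundle $(E,\Phi)$ has a harmonic metric $h_t$ for each multiple $t\Phi$ of its Higgs field \cite{Hit1},\cite{Sim}, and a basic problem is to say how fast this metric can change with $t$. There are precise asymptotic results for large $t$ under hypotheses on the spectral curve \cite{CL},\cite{MSWW},\cite{Moc},\cite{MS}. Inequalities valid for all $t$ were found for cyclic Higgs bundles by S.Dai and Q.Li \cite{DL}, and recently T.Hu \cite{Hu} obtained the sharp bound on the derivative of $h_t$ in rank two. In higher rank no such bound seems to have been known.

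We solve the problem here for every rank, and indeed for every complex simple group over any compact K\"ahler manifold. The logarithmic derivative of the metric lies at each point in the convex hull of the conjugates of $\rho^\vee$, half the sum of the positive coroots. For a bundle of rank $r$, with $\det h_t$ held fixed, this gives
$$t^{-(r-1)}h_1\le h_t\le t^{r-1}h_1\qquad (t\ge 1).$$
No constant depending on the Higgs bundle or the manifold appears. The estimate is sharp and we determine all the cases of equality.

Because it is uniform, the estimate can be used where asymptotic methods cannot. We show that on an arbitrary open Riemann surface, with no growth condition, a harmonic metric for $\Phi$ yields one for $t\Phi$. We then show that the $\C^*$-action on the moduli space is bi-Lipschitz for the hyperk\"ahler metric, with optimal exponent the Coxeter number, and that the curvature of the hyperholomorphic line bundle is bounded. These statements include the singular fibres of the Hitchin map. Finally, when the rank and degree are coprime, they identify the holomorphic tensors of polynomial growth with the algebraic ones.

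\section{The pointwise estimate}
\subsection{The linearized equation}\label{lin}
Let $X$ be a connected K\"ahler manifold and $G$ a connected complex simple Lie group with maximal compact subgroup $K$. A Higgs bundle consists of a holomorphic principal $G$-bundle $E$ and a holomorphic section $\Phi$ of $\ad E\otimes\Omega^1$ with $[\Phi\wedge\Phi]=0$. A {\it metric} $h$ is a reduction of $E$ to $K$. It defines a connection $\nabla$ with curvature $F_h$, a hermitian metric on each associated vector bundle, and an adjoint $a\mapsto a^*$ on $\ad E$. We call $h$ {\it harmonic}, in any dimension, if
\begin{equation}
\Lambda(F_h+[\Phi,\Phi^*])=0.
\label{hit}
\end{equation}
A Higgs vector bundle of rank $r\ge2$ is included by fixing the metric on its determinant and taking $G=PGL(r,\C)$.

Suppose that $h_t$, $t>0$, is a smooth family of harmonic metrics for $t\Phi$. Define a self-adjoint section $\xi$ of $\ad E$ by
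$$2\xi=h_t^{-1}\,t\frac{\partial h_t}{\partial t},$$
so that for a fixed vector $v$ in an associated bundle
\begin{equation}
t\frac{\partial}{\partial t}\vert v\vert_{h_t}^2=2\langle \xi v,v\rangle_{h_t}.
\label{der}
\end{equation}
Replacing $\Phi$ by a multiple, it is enough to study $\xi$ at $t=1$.

Take holomorphic normal coordinates at a point and write $\Phi=\sum\phi_jdz_j$, declaring the $dz_j$ to be orthonormal. In a holomorphic frame, equation (\ref{hit}) for $t\Phi$ at this point is $\sum\partial_{\bar j}(h^{-1}\partial_jh)=t^2\sum[\phi_j,\phi_j^*]$. The derivative of $h^{-1}\partial_jh$ with respect to $t$ is $2\nabla_j\xi$ and that of $\phi_j^*$ is $2[\phi_j^*,\xi]$. Hence
$$\sum_j\nabla_{\bar j}\nabla_j\xi=\sum_j[\phi_j,(\phi_j+[\xi,\phi_j])^*].$$
The self-adjoint part of the left hand side is $\Delta\xi/4$, where $\Delta=\tr\nabla^2$. So for every self-adjoint $\eta$ we have, pointwise,
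\begin{equation}
\langle\Delta\xi,\eta\rangle=4\re\langle[\eta,\Phi],\Phi+[\xi,\Phi]\rangle.
\label{main}
\end{equation}

If $X$ is compact and $(E,\Phi)$ is stable then $h_t$ exists and is unique for each $t>0$ (\cite{Hit1},\cite{Sim}, and \cite{BS} for principal bundles). Stability also implies that a covariant constant self-adjoint section of $\ad E$ which commutes with $\Phi$ is zero. The linearization of (\ref{hit}) has quadratic form $\int\vert\nabla\eta\vert^2+4\vert[\eta,\Phi]\vert^2$ and is therefore invertible, so $h_t$ is smooth in $t$ by the implicit function theorem.

\subsection{A norm on self-adjoint elements}\label{norm}
Choose a maximal abelian subspace $\lie{a}\subset i\lie{k}$ and simple roots $\alpha_1,\dots,\alpha_\ell$, with coroots $\alpha_k^\vee$ and fundamental weights $\varpi_k$. Then $\rho^\vee\in\lie{a}$ is defined by $\alpha_k(\rho^\vee)=1$ for all $k$. The highest root takes the value $c-1$ on $\rho^\vee$, where $c$ is the Coxeter number.

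Each $\xi\in i\lie{k}$ is conjugate under $K$ to a unique element $\xi^+$ of the closed positive chamber, and we put
$$\nu(\xi)=\max_k\frac{\varpi_k(\xi^+)}{\varpi_k(\rho^\vee)}.$$
By Kostant's convexity theorem \cite{Kos} this is the norm whose unit ball is the convex hull of the orbit of $\rho^\vee$. In particular $\nu(-\xi)=\nu(\xi)$, since $-\rho^\vee$ is conjugate to $\rho^\vee$. In the irreducible representation of highest weight $\lambda$ the largest eigenvalue of $\xi$ is $\lambda(\xi^+)$, so all the eigenvalues have absolute value at most $\nu(\xi)\lambda(\rho^\vee)$.

\begin{ex}
For $\lie{g}=\lie{sl}(r,\C)$ we have $c=r$ and $2\rho^\vee={\rm diag}(r-1,r-3,\dots,1-r)$. The inequality $\nu(\xi)\le1$ says that for each $k$ the sum of the $k$ largest eigenvalues of $\xi$ is at most $k(r-k)/2$.
\end{ex}

Let $\eta_k\in\lie{a}$ correspond to $\varpi_k$ under the inner product. Kostant's theorem also gives
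\begin{equation}
\varpi_k(\xi^+)=\max\{\langle\eta,\xi\rangle:\eta\in\Ad K(\eta_k)\}.
\label{supp}
\end{equation}
The roots with $\alpha(\eta_k)>0$ are the positive roots which involve $\alpha_k$, and so
\begin{equation}
\alpha(\eta_k)>0\quad\Longrightarrow\quad\alpha(\xi^+)\ge\alpha_k(\xi^+).
\label{nil}
\end{equation}

We shall need the fact that, where $\alpha_k(\xi^+)>0$, the maximum in (\ref{supp}) is attained at a single point which depends smoothly on $\xi$. To see this take $\xi=\xi^+$. A maximizing $\eta$ commutes with $\xi$, so the centralizer of $\xi$ in $K$ moves it to $w\eta_k$ for some $w$ in the Weyl group. If $w\varpi_k\ne\varpi_k$ then $\varpi_k-w\varpi_k$ is a sum of simple roots including $\alpha_k$, and is positive on $\xi$. Thus $w\eta_k=\eta_k$. The centralizer is connected and by (\ref{nil}) its roots vanish on $\eta_k$, so it fixes $\eta_k$, and hence $\eta=\eta_k$. The second derivative of $\langle\eta,\xi\rangle$ in the direction $[a,\eta_k]$, for $a\in\lie{k}$ with root components $a_\alpha$, is $-\sum\alpha(\xi)\alpha(\eta_k)\vert a_\alpha\vert^2$. By (\ref{nil}) the maximum is nondegenerate, and smoothness follows.

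\subsection{The maximum principle}
The next result is local. It follows the method of invariant convex sets for elliptic systems \cite{Wei}, and for $\lie{sl}(2,\C)$ it amounts to the maximum principle for the positive eigenvalue used in \cite{Hu}. The reason for choosing $\rho^\vee$ is that, along the whole of the $k$th face of the convex set, every root with $\alpha(\eta_k)>0$ is at least $1$. This is just what is needed to absorb the inhomogeneous term in (\ref{main}).

\begin{thm}\label{max} Let $\xi$ be a self-adjoint solution of (\ref{main}) on a connected open set. Suppose that $\nu(\xi)\le m$ for a constant $m\ge1$, and define the non-negative functions
$$d_j=\varpi_j(m\rho^\vee-\xi^+).$$
If $d_k$ vanishes at one point then it vanishes identically. In that case there is a covariant constant section $\eta$ of $\ad E$ such that, in any unitary frame at a point for which $\xi=\xi^+$, we have $\eta=\eta_k$ and the root components of $\Phi$ satisfy
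\begin{equation}
\alpha(\eta)(\alpha(\xi)+1)\Phi_\alpha=0.
\label{eq}
\end{equation}
\end{thm}

\begin{prf} Since $m\rho^\vee-\xi^+=\sum d_j\alpha_j^\vee$, and $\alpha_k(\alpha_j^\vee)\le0$ for $j\ne k$,
\begin{equation}
\alpha_k(\xi^+)=m-2d_k+\sum_{j\ne k}\vert\alpha_k(\alpha_j^\vee)\vert\,d_j\ \ge\ 1-2d_k.
\label{cartan}
\end{equation}
Fix a point $x$ and a frame there in which $\xi=\xi^+$. Then (\ref{main}) reads
\begin{equation}
\langle\Delta\xi,\eta_k\rangle=4\sum_\alpha\alpha(\eta_k)(\alpha(\xi)+1)\vert\Phi_\alpha\vert^2.
\label{sum}
\end{equation}
By (\ref{nil}) and (\ref{cartan}), if $\alpha(\eta_k)>0$ then $\alpha(\xi)+1\ge2-2d_k$, and if $\alpha(\eta_k)<0$ then $\alpha(\xi)+1\le2d_k$. In either case
\begin{equation}
\alpha(\eta_k)(\alpha(\xi)+1)\ge-2\vert\alpha(\eta_k)\vert\,d_k.
\label{term}
\end{equation}
Thus $\langle\Delta\xi,\eta_k\rangle\ge-Cd_k$, with a constant $C>0$ which is uniform on compact sets.

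Extend $\eta_k$ to a local section $\tilde\eta$ by parallel transport along the geodesics from $x$, so that $\nabla\tilde\eta$ and $\Delta\tilde\eta$ vanish at $x$. By (\ref{supp}) the smooth function $u=m\varpi_k(\rho^\vee)-\langle\tilde\eta,\xi\rangle$ satisfies $u\ge d_k$, with equality at $x$, and we have shown that $\Delta u(x)\le Cd_k(x)$. So the continuous function $d_k$ satisfies $\Delta d_k\le Cd_k$ in the sense of barriers. It follows that $d_k\cos(\sqrt C s)$, on the product with a small interval in $s$ about $0$, is non-negative and superharmonic in the same sense. Calabi's strong maximum principle \cite{Cal} says that such a function is constant if it attains its minimum. The zero set of $d_k$ is therefore open as well as closed, and $d_k\equiv0$.

Now $\alpha_k(\xi^+)\ge m$ everywhere. By Section \ref{norm} the maximizing element in (\ref{supp}) defines a smooth section $\eta$, which commutes with $\xi$ and has $\langle\eta,\xi\rangle$ constant. It is a critical point on its orbit, so $\langle\nabla\eta,\xi\rangle=0$. Hence $\langle\eta,\nabla\xi\rangle=0$, and taking the divergence,
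\begin{equation}
\langle\nabla\eta,\nabla\xi\rangle+\langle\eta,\Delta\xi\rangle=0.
\label{two}
\end{equation}
For a tangent vector $v$ we may write $\nabla_v\eta=[a,\eta]$ with $a\in\lie{k}$. Differentiating $[\xi,\eta]=0$ shows that $\nabla_v\xi-[a,\xi]$ commutes with $\eta$, and so is orthogonal to $[a,\eta]$. Therefore
$$\langle\nabla_v\eta,\nabla_v\xi\rangle=\sum_\alpha\alpha(\eta)\alpha(\xi)\vert a_\alpha\vert^2,$$
which by (\ref{nil}) is positive unless $\nabla_v\eta=0$. By (\ref{term}) each summand in (\ref{sum}) is now non-negative too. So (\ref{two}) gives both $\nabla\eta=0$ and (\ref{eq}).
\end{prf}

\subsection{Compact manifolds}
We say that a Higgs bundle is of {\it Borel type} if $E$ reduces holomorphically to the maximal torus in such a way that $\Phi$ takes values in the sum of the negative simple root spaces. For vector bundles this means that $E=L_1\oplus\dots\oplus L_r$ is a sum of line bundles and the trace-free part of $\Phi$ maps $L_i$ to $L_{i+1}\otimes\Omega^1$.

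\begin{ex}
Suppose that $(E,\Phi)$ is stable and of Borel type. Then $\rho^\vee$ is a holomorphic section of $\ad E$, and for $t\in\C^*$ the automorphism $t^{\rho^\vee}$ of the adjoint bundle carries $t\Phi$ to $\Phi$. Uniqueness of the harmonic metric, applied with $\vert t\vert=1$, shows that $\rho^\vee$ is self-adjoint. Applied with $t>0$ it shows that $h_t$ is the pull-back of $h_1$, and so $\xi=\rho^\vee$. On a Riemann surface of genus at least two there is such a bundle for every $G$, namely the uniformizing Higgs bundle of \cite{Hit2}, whose root line bundles are $K_X^{\alpha(\rho^\vee)}$.
\end{ex}

This example is the extreme case:

\begin{thm}\label{bound} Let $(E,\Phi)$ be a stable $G$-Higgs bundle on a compact K\"ahler manifold. Then $\nu(\xi)\le1$ at every point and for every $t>0$. If equality holds at one point for one value of $t$, then $(E,\Phi)$ is of Borel type and $\xi=\rho^\vee$.
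\end{thm}

\begin{prf} Let $m$ be the maximum of $\nu(\xi)$ and suppose that $m\ge1$. Some $d_k$ has a zero, so Theorem \ref{max} provides a non-zero covariant constant section $\eta$. By stability $[\eta,\Phi]\ne0$ at some point $x$. From (\ref{eq}) there is at $x$ a root with $\alpha(\eta)\ne0$ and $\alpha(\xi)=-1$. This root is negative, and applying (\ref{nil}) to $-\alpha$ together with (\ref{cartan}) gives
$$1\ \ge\ \alpha_k(\xi^+)=m+\sum_{j\ne k}\vert\alpha_k(\alpha_j^\vee)\vert\,d_j(x).$$
Hence $m=1$, which proves the inequality.

We see also that $d_j(x)=0$ for each $j$ adjacent to $k$ in the Dynkin diagram. The diagram is connected, so by repeating the argument every $d_j$ vanishes identically and $\xi^+=\rho^\vee$. The $\ell$ covariant constant sections so obtained reduce $E$, with its connection, to the maximal torus. Every root is non-zero on some $\eta_j$, so by (\ref{eq})
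$$\Phi=\Phi_0+\sum_j\Phi_{-\alpha_j}$$
where $\Phi_0$ takes values in the Cartan subalgebra. Each $\Phi_{-\alpha_j}$ is holomorphic, and it is not identically zero since $\eta_j$ does not commute with $\Phi$.

It remains to show that $\Phi_0=0$. The curvature takes values in the Cartan subalgebra, so the component of (\ref{hit}) in the root space of $-\alpha_j$ says that the covectors $\alpha_j(\Phi_0)$ and $\Phi_{-\alpha_j}$ are orthogonal. The same component of $[\Phi\wedge\Phi]=0$ says that they are proportional. Thus $\alpha_j(\Phi_0)$ vanishes on a dense set for each $j$, and $\Phi_0=0$.
\end{prf}

Integrating (\ref{der}), a vector $v$ in the bundle associated to the representation of highest weight $\lambda$ satisfies
\begin{equation}
t^{-\lambda(\rho^\vee)}\vert v\vert_{h_1}\le\vert v\vert_{h_t}\le t^{\lambda(\rho^\vee)}\vert v\vert_{h_1}\qquad(t\ge1),
\label{finite}
\end{equation}
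and the Borel type bundles show that neither exponent can be improved.

\begin{exs}

\noindent i) For a vector bundle of rank $r$ this is the inequality of the Introduction. Applied to exterior powers it says more: for any $k$-dimensional subspace $S$ of a fibre, $t^{k(r-k)}\det(h_t\vert_S)$ is non-decreasing in $t$ and $t^{-k(r-k)}\det(h_t\vert_S)$ is non-increasing.

\noindent ii) In the adjoint representation the eigenvalues of $\xi$ lie between $1-c$ and $c-1$. The energy density $e_t=\vert t\Phi\vert^2_{h_t}$ therefore satisfies
$$-2(c-2)\,e_t\le t\frac{\partial e_t}{\partial t}\le2c\,e_t.$$
When $c=2$ this is the pointwise monotonicity conjectured in \cite{DL} and proved in \cite{Hu}. For $c>2$ we obtain only the monotonicity of $t^{2(c-2)}e_t$, and make no claim about that of $e_t$.
\end{exs}

\section{Global consequences}
\subsection{Open Riemann surfaces}
On a noncompact Riemann surface a Higgs bundle may have many harmonic metrics or none. Without hypotheses at infinity there is no stability condition from which to read off invariance under scaling, and the existence theorems of Li and Mochizuki \cite{LM1},\cite{LM2},\cite{LM3} assume some extra structure on the Higgs field.

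We use two facts, for which see \cite{Don} and \cite[Section 2]{LM1}. First, on a relatively compact domain with smooth non-empty boundary, a Higgs vector bundle has a unique solution of $F_h+[\Phi,\Phi^*]=0$ with given smooth boundary values. Secondly, a sequence of solutions on an exhaustion by such domains, bounded above and below by fixed multiples of one metric, has a subsequence which converges smoothly on compact sets.

\begin{thm} Let $(E,\Phi)$ be a Higgs vector bundle of rank $r$ on any noncompact Riemann surface, with a harmonic metric $h$. Then for each $t\in\C^*$ the Higgs bundle $(E,t\Phi)$ has a harmonic metric $h'$ with $\det h'=\det h$ and
$$T^{-(r-1)}h\le h'\le T^{r-1}h,\qquad T=\max(\vert t\vert,\vert t\vert^{-1}).$$
\end{thm}

\begin{prf} The equation depends only on $\vert t\vert$, so let $t>0$. We may also assume $r\ge2$. Exhaust the surface by connected relatively compact domains $X_n$ with smooth boundary, and let $h_{n,t}$ be the harmonic metric for $t\Phi$ on $X_n$ which agrees with $h$ on the boundary. By uniqueness $h_{n,1}=h$. The linearized Dirichlet problem is invertible, so $h_{n,t}$ depends smoothly on $t$. The function $\log(\det h_{n,t}/\det h)$ is harmonic and vanishes on the boundary, so it is zero.

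Thus $\xi$ is a trace-free solution of (\ref{main}) which vanishes on $\partial X_n$. If the maximum $m$ of $\nu(\xi)$ were at least $1$, it would be attained in the interior. Theorem \ref{max} would then give $\nu(\xi)\equiv m$, contradicting the boundary condition. So $\nu(\xi)<1$, and on integrating (\ref{der}) we obtain the stated inequalities for $h_{n,t}$. They are independent of $n$, and we take $h'$ to be the limit of a subsequence.
\end{prf}

In other words, a class of mutually bounded metrics on $E$ contains a harmonic metric for $\Phi$ if and only if it contains one for $t\Phi$.

\subsection{The hyperk\"ahler metric}\label{hk}
Now let $X$ be a compact Riemann surface of genus at least two and $M$ the moduli space of stable $G$-Higgs bundles, regarded if necessary as an orbifold. We recall its hyperk\"ahler metric $g$ from \cite{Hit1}. A tangent vector $v$ is represented by a pair
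$$(a,\psi)\in\Omega^{0,1}(\ad E)\oplus\Omega^{1,0}(\ad E),\qquad\bar\partial\psi+[a,\Phi]=0,$$
modulo the pairs $(\bar\partial u,[\Phi,u])$. Then $g(v,v)$ is the minimum of $\Vert a\Vert^2+\Vert\psi\Vert^2$ over all representatives, the $L^2$ norms being taken in the harmonic metric, and the minimizing representative is called harmonic.

The function $f=\Vert\Phi\Vert^2/2$ has derivative $\re\int\langle\Phi,\psi\rangle$ on a harmonic representative. Its gradient $Y$ is therefore the class of $(0,\Phi)$, which generates the action $\Phi\mapsto e^s\Phi$, and
\begin{equation}
\vert Y\vert^2\le2f.
\label{grad}
\end{equation}
At a critical point the eigenvalues of the Hessian of $f$ are the integer weights of the $\C^*$-action, and these are known to lie between $1-c$ and $c$ \cite{Hit2}. The same bounds in fact hold everywhere.

\begin{thm}\label{hess} At every point of $M$,
$$(1-c)\,g\le\Hess f\le c\,g.$$
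Equivalently, the action of $t\ge1$ satisfies $t^{1-c}\vert v\vert\le\vert t_*v\vert\le t^c\vert v\vert$ for every tangent vector $v$. The extreme eigenvalues occur only at Higgs bundles of Borel type, and both occur at the uniformizing bundle.
\end{thm}

\begin{prf} Let $(a,\psi)$ be the harmonic representative of $v$. Then $(a,t\psi)$ represents $t_*v$, so
$$\vert t_*v\vert^2\le\Vert a\Vert^2_{h_t}+t^2\Vert\psi\Vert^2_{h_t}$$
for all $t>0$, with equality at $t=1$. The two sides thus have the same derivative at $t=1$. Since ${\mathcal L}_Yg=2\Hess f$, equation (\ref{der}) gives
$$\Hess f(v,v)=\int_X\langle[\xi,a],a\rangle+\langle\psi+[\xi,\psi],\psi\rangle.$$
By Theorem \ref{bound} the eigenvalues of $\ad\xi$ lie in $[1-c,c-1]$, and the bounds on the Hessian follow. Integrating them along the flow gives the bounds on $t_*$.

If $\Hess f$ has eigenvalue $c$ or $1-c$, then $\ad\xi$ has eigenvalue $\pm(c-1)$ at some point of $X$. There $\nu(\xi)=1$, so the bundle is of Borel type. For the uniformizing bundle the highest and lowest root line bundles are $K_X^{c-1}$ and $K_X^{1-c}$. The pairs $(0,\psi)$ with $\psi\in H^0(X,K_X^c)$, and $(a,0)$ with $a$ a harmonic form for $H^1(X,K_X^{1-c})$, are harmonic representatives and give the two extreme values.
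\end{prf}

Haydys \cite{Hay} (see also \cite{Hit3}) showed that a circle action such as this one determines a closed $2$-form which is of type $(1,1)$ for every complex structure of the hyperk\"ahler family. When the K\"ahler class is integral it is the curvature of the hyperholomorphic line bundle. With $I$ the complex structure of Higgs bundles and $\omega_1(u,v)=g(Iu,v)$, this form is
$$F(u,v)=\omega_1(u,v)-2\Hess f(Iu,v).$$
Theorem \ref{hess} therefore gives the sharp curvature bound
$$-(2c-1)\,\omega_1\le F\le(2c-1)\,\omega_1$$
on the whole moduli space, independently of the Riemann surface and its genus.

\subsection{Tensors of polynomial growth}
Finally take $M$ to be the moduli space of stable Higgs bundles of rank $r\ge2$ with trace-free Higgs field and fixed determinant of degree coprime to $r$. It is a smooth connected quasi-projective variety, the metric is complete, and the Hitchin map $\pi=(\tr\Phi^2,\dots,\tr\Phi^r)$ is proper \cite{Hit1},\cite{Nit}. Let $R$ be the distance from a base point. A tensor has {\it polynomial growth} if its norm is bounded by a polynomial in $R$.

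\begin{thm} A holomorphic tensor field on $M$ has polynomial growth for the hyperk\"ahler metric if and only if it is algebraic.
\end{thm}

\begin{prf} Choose norms on the spaces $H^0(X,K_X^j)$ and put $N=\max_j\Vert\tr\Phi^j\Vert^{1/j}$. This function is proper and $N(t\cdot x)=\vert t\vert N(x)$. So each point with $N\ge1$ has the form $t\cdot b$, where $t=N$ and $b$ lies in the compact set $B=N^{-1}(1)$.

We first compare $N$ with $R$, writing $C$ for various constants. Integrating the pointwise inequality $\vert\tr\Phi^j\vert^{2/j}\le C\vert\Phi\vert^2$ over $X$ gives $N^2\le Cf$. By (\ref{grad}) the function $\sqrt{2f}$ is Lipschitz, and so $N\le C(1+R)$. In the other direction, $Y$ is invariant under its own flow, so Theorem \ref{hess} gives $\vert Y(t\cdot b)\vert\le t^r\vert Y(b)\vert$. Hence $R\le CN^r$ where $N\ge1$. Thus polynomial growth in $R$ is the same as polynomial growth in $N$.

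Let $\tau$ be a holomorphic tensor with $p$ indices which is homogeneous of weight $w$, meaning that $t^*\tau=t^w\tau$. By Theorem \ref{hess},
\begin{equation}
t^{w-pr}\vert\tau(b)\vert\le\vert\tau(t\cdot b)\vert\le t^{w+pr}\vert\tau(b)\vert\qquad(t\ge1).
\label{weight}
\end{equation}
An algebraic tensor is a finite sum of homogeneous ones, and so has polynomial growth.

Conversely suppose that $\vert\tau\vert\le C(1+N)^d$. The circle acts isometrically, so the Fourier components $\tau_w$ of $\tau$ satisfy the same bound, and being holomorphic they are homogeneous. If $w>d+pr$ then (\ref{weight}) shows that $\tau_w$ vanishes on $B$, hence on the open set $N>0$, hence everywhere. At a point where $\Phi=0$ the weights on the tangent space are $0$ and $1$, and the Taylor expansion there shows that $\tau_w=0$ for $w<-p$. So $\tau$ is a finite sum of homogeneous tensors.

These are algebraic. Indeed, since $\pi$ is proper, the direct image of the tensor bundle is a coherent algebraic sheaf on the Hitchin base, and its analytification is the analytic direct image. It is generated by finitely many homogeneous algebraic sections $\sigma_i$, so by Cartan's Theorem B we have $\tau_w=\sum u_i\sigma_i$ with $u_i$ entire functions on the base. Averaging over the circle we may take each $u_i$ to be homogeneous. The weights on the base are positive, so the $u_i$ are then polynomials.
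\end{prf}

\end{document}
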